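\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}

\title{Finitely generated unimodular random hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A \emph{unimodular random hyperbolic $n$-manifold} is a random pointed (complete, connected) hyperbolic manifold $(M,p)$ that obeys the mass transport principle, see Definition \ref{unimodulardef}. Such objects are the quotients of $\HH^n$ by discrete, torsion free invariant random subgroups of $\Isom(\HH^n)$. Regular covers of finite volume orbifolds are examples, but in every dimension there are uncountably many ergodic examples that do not come from any lattice. In this paper we show that when $\pi_1M$ is finitely generated, only surface groups and free products can be responsible for such examples.

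\begin{theo}\label{main}
Let $(M,p)$ be a unimodular random hyperbolic $n$-manifold, $n\geq 3$. Almost surely, if $\pi_1M$ is finitely generated, then one of the following holds:
\begin{enumerate}
\item $M$ is a regular cover of a finite volume hyperbolic orbifold,
\item $\pi_1M$ is the fundamental group of a closed surface,
\item $\pi_1M$ is a nontrivial free product.
\end{enumerate}
\end{theo}

When $n=3$, the doubly degenerate manifolds fall under (2) and (3), and there are uncountably many ergodic examples of this kind for which (1) fails \cite{7s}. In higher dimensions, (2) and (3) force $M$ to have at most one end of infinite volume. This gives:

\begin{cor}\label{endscor}
Let $(M,p)$ be a unimodular random hyperbolic $n$-manifold, $n\geq 4$. Almost surely, if $\pi_1M$ is finitely generated, then either $M$ has exactly one infinite volume end, or $M$ is a regular cover of a finite volume orbifold.
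\end{cor}

By the theorem of Biringer--Raimbault \cite{BR}, the infinite volume ends of a unimodular random manifold number $0$, $1$ or $2$, or form a Cantor set. In three of these four cases, then, finite generation implies (1) as soon as $n\geq 4$. The two-ended case of this statement is false for $n=3$.

One question is left open: we do not know whether (2) or (3) can hold without (1) when $n\geq 4$. Note that to exclude (2) altogether, one would have to show that no closed hyperbolic $4$-manifold is a surface bundle over a surface.

\subsection{Context, definitions and consequences}\label{context}
We use the framework of Ab\'ert--Biringer \cite{AB}, to which we refer for the Borel structure on spaces of pointed manifolds.

\begin{definition}\label{unimodulardef}
A random pointed Riemannian manifold $(M,p)$ is \emph{unimodular} if every nonnegative Borel function $f$ of doubly pointed manifolds satisfies the \emph{mass transport principle}, or MTP:
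$$\E\int_M f(M,p,q)\,dq=\E\int_M f(M,q,p)\,dq.$$
\end{definition}

For instance, the leaf through a random point of a Riemannian foliated space with a completely invariant probability measure is unimodular \cite{AB}. So Theorem \ref{main} and Corollary \ref{endscor} apply to the generic leaves of such a space, if its leaves are hyperbolic.

\begin{definition}
An \emph{invariant random subgroup}, or IRS, of a Lie group $G$ is a Borel probability measure on the Chabauty space of closed subgroups of $G$ that is invariant under conjugation.
\end{definition}

Every unimodular random hyperbolic $n$-manifold has the form $\Lambda\backslash\HH^n$, where the law of $\Lambda$ is a discrete, torsion free IRS of $\Isom(\HH^n)$, see \cite[\S 2]{AB}.

In a center free simple Lie group of higher rank, the Stuck--Zimmer theorem \cite{SZ} says that a nontrivial discrete ergodic IRS is a random conjugate of a lattice. In $\Isom(\HH^n)$ there are also the normal subgroups of lattices, and the many further examples built by gluing in \cite{7s}. General results on this larger class concern ends and dynamics: see \cite{BR}, its stationary versions \cite{HK,LS}, and \cite{GLLN}.

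The finitely generated members of the class are understood in low dimensions. For $n=2$, the nontrivial ones are lattices, see \cite{BR}. For $n=3$, Ab\'ert--Biringer \cite{AB} proved that the nontrivial torsion free ones are lattices or (virtually) doubly degenerate surface groups. Their proof depends on the tameness theorem, which has no analogue for $n\geq4$, where finitely generated discrete groups need not even be finitely presented \cite{KP}.

Ab\'ert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet \cite{7s} asked whether there are finitely generated IRSs other than lattices when $n\geq 4$. Examples are provided by the finitely generated normal subgroups of lattices found by Jankiewicz--Norin--Wise \cite{JNW} and Italiano--Martelli--Migliorini \cite{IMM}. To our knowledge, no classification result was available in any dimension $n\geq4$. The following form of Theorem \ref{main}, which allows torsion, can be viewed as a Stuck--Zimmer theorem for $\Isom(\HH^n)$.

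\begin{theo}[Finitely generated IRSs]\label{irs}
Let $\mu$ be an ergodic discrete IRS of $G=\Isom(\HH^n)$, $n\geq3$. Suppose that $\mu$-almost every subgroup is finitely generated, one-ended and not virtually a closed surface group. Then $\mu$ is concentrated on the conjugacy class of a single subgroup $\Lambda$, whose normalizer is a lattice in $G$.

Moreover, if $\Lambda'$ arises in the same way from such an IRS $\mu'$, then every isomorphism $\Lambda\to\Lambda'$ is a conjugation in $G$. In particular, there are only countably many such IRSs.
\end{theo}

Here is the plan of the proof. After passing to finite index, the random subgroup is the image of a fixed group $\Gamma$, and the IRS becomes an $\Aut(\Gamma)$-invariant measure $\nu$ on the space of conjugacy classes of representations of $\Gamma$. In \S\ref{couplings} we prove that every invariant self-coupling of such a measure lives on the diagonal. In \S\ref{proofs} we apply this twice. A nontrivial JSJ splitting of $\Gamma$ would give a coupling by a Dehn twist, so $\Gamma$ does not split. This makes $\nu$ a finite measure, and then the coupling $\nu\times\nu$ shows that $\nu$ is a point mass.

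The argument draws on the following earlier work. We quote the compactness theorem of Morgan, Bestvina and Paulin \cite{Mor,Bes,Pau}, Guirardel's version of Rips' theorem \cite{Gui}, and the JSJ theory of Guirardel--Levitt \cite{GL}. Playing a Dehn twist against Mostow rigidity is a classical argument for lattices. The last step of \S\ref{couplings} is the rigidity theorem of Bader--Furman--Sauer \cite{BFS} for \emph{integrable} measure equivalence couplings. Our couplings come with no integrability, and the main work is to derive it from the one-endedness of $\Gamma$. The three lemmas used for this have known models. Lemma \ref{quasi} is a continuous version of the bicombings of \cite{MMS}, Lemma \ref{poincare} is Pansu's homotopy formula \cite{Pan} in an $L^1$ setting, and Lemma \ref{h1} is the relation between ends and $\ell^1$-cohomology, see e.g.\ \cite{Gou}.

\section{Ends, free products and the proof of Corollary \ref{endscor}}\label{ends}

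A \emph{neighborhood} of an end of $M$ will mean the component of $M\setminus K$ that contains the end, for some compact $K$. An end has \emph{infinite volume} if all its neighborhoods do. We call a connected open set $U\subset M$ \emph{full} if $\pi_1U\to\pi_1M$ is onto. The first lemma is a mass transport argument of the kind used in \cite{BR}.

\begin{lem}\label{full}
Let $(M,p)$ be a unimodular random hyperbolic manifold. Almost surely, if $\pi_1M$ is finitely generated, then every neighborhood of every infinite volume end of $M$ is full.
\end{lem}

\begin{proof}
For an integer $R$, let $D_R\subset M$ be the closed set of points $x$ such that $\pi_1(M,x)$ is generated by loops of length at most $R$. If $D_R\neq\emptyset$, let each $q\in M$ send a unit mass, spread uniformly over the $1$-neighborhood of the set of points of $D_R$ that are nearest to $q$. If $D_R=\emptyset$, no mass is sent. Let $g$ be the density of the mass received. The MTP gives $\E\, g(p)\leq1$, and applying it again,
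$$\E\int_{B_M(p,r)}g=\E\big[g(p)\,\vol\, B_M(p,r)\big]\leq \vol\, B_{\HH^n}(r).$$
So almost surely, for every $R$, all bounded sets receive finite mass.

Take $R$ with $D_R\neq\emptyset$, and let $U$ be an infinite volume component of $M\setminus K$, with $K$ compact. Suppose that $D_R\cap U$ is bounded, and let $K'$ be a compact set containing it and $K$. A shortest path from $q\in U$ to $D_R$ has to meet $K'$, so it ends within distance $\max_{K'}d(\cdot,D_R)$ of $K'$. Then all the mass sent by $U$ lands in a bounded set, which is impossible. Hence $U$ contains a point of $D_R$ at distance more than $R$ from $K$, and the generating loops at this point lie in $U$.
\end{proof}

\begin{lem}\label{twoends}
Let $M$ be a hyperbolic $n$-manifold, $n\geq3$, with two distinct ends all of whose neighborhoods are full. Then $H_{n-1}(M;\Z/2)\neq0$, and $\pi_1M$ is not a nontrivial free product.
\end{lem}

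\begin{proof}
All homology and intersection numbers are mod $2$. Let $\ell$ be a proper line joining the two ends. A compact hypersurface that separates these ends has intersection number $1$ with $\ell$, so $H_{n-1}(M)\neq0$.

Suppose that $\pi_1M=\Gamma_1*\Gamma_2$ nontrivially. Since $M$ is aspherical, $H_{n-1}(M)=H_{n-1}(\Gamma_1)\oplus H_{n-1}(\Gamma_2)$. So for one of the corresponding infinite covers $\pi:\hat M\to M$, there is an $(n-1)$-cycle $z$ in $\hat M$ with $\pi(z)\cdot\ell=1$. Let $U_\pm$ be neighborhoods of the two ends that miss $\pi(z)$. Let $\sigma$ be a compact subarc of $\ell$ such that the two remaining rays, with their endpoints, lie in $U_-$ and $U_+$.

The preimages $\hat U_\pm\subset\hat M$ are connected, full and disjoint from $z$. Every loop in $\hat M$ can be homotoped into $\hat U_+$, so it has zero intersection with $z$. Therefore all paths from $\hat U_-$ to $\hat U_+$ have the same intersection number with $z$. This applies to the infinitely many lifts of $\sigma$, of which only finitely many meet $z$. So the common intersection number is $0$. Summing over the lifts gives $\pi(z)\cdot\sigma=0$, a contradiction.
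\end{proof}

Corollary \ref{endscor} now follows from Theorem \ref{main}. If $M$ has no infinite volume end, it has finite volume. If it has at least two, Lemmas \ref{full} and \ref{twoends} rule out (3). They also rule out (2), since a surface group has no homology in degree $n-1\geq3$.

\section{Markings, couplings and their rigidity}\label{couplings}

From now on $X=\HH^n$ with $n\geq3$, and $G=\Isom(X)$. We fix $o\in X$ and normalize the Haar measure of the unimodular group $G$ so that $g\mapsto go$ pushes it to the volume of $X$. The letter $C$ denotes constants that depend only on $n$.

Let $\Gamma$ be a torsion free group with a finite symmetric generating set $S$. A \emph{marking} is a discrete, faithful representation $\rho:\Gamma\to G$ whose limit set is all of $\partial X$. The image of a marking fixes no point of $\partial X$. It has trivial centralizer, and hence discrete normalizer. For any finite generating set $\Sigma\subset\Gamma$, the function
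$$y\longmapsto\sum_{\gamma\in\Sigma}\cosh d(y,\rho(\gamma)y)$$
attains its minimum at a unique point $c_\rho(\Sigma)\in X$. Indeed, a computation in the hyperboloid model shows that along any geodesic it has the form $a_+e^{2t}+a_0+a_-e^{-2t}$, where $a_\pm>0$ because $\rho(\Gamma)$ fixes neither endpoint.

Let $\cH=\cH(\Gamma)$ be the Borel subset of $G^S$ formed by the markings. The group $G$ acts freely on $\cH$ by conjugation, and $\rho\mapsto c_\rho(S)$ is an equivariant map to a space with compact stabilizers. So $\cK=\cH/G$ is a standard Borel space, and $\cH\cong G\times\cK$. The $\sigma$-finite $G$-invariant measures on $\cH$ are exactly the products $\tilde\nu=\mathrm{Haar}\times\nu$, where $\nu$ is $\sigma$-finite on $\cK$.

The group $\Aut(\Gamma)$ acts freely on $\cH$ by precomposition. This action commutes with $G$, and inner automorphisms act trivially on $\cK$. The orbits are the fibers of the Borel map $\rho\mapsto\rho(\Gamma)$, so by the Lusin--Novikov theorem every subgroup $A\leq\Aut(\Gamma)$ has a Borel fundamental domain $\mathcal F\subset\cH$. If $\nu$ is $A$-invariant then so is $\tilde\nu$, as $G$ is unimodular. We call $\tilde\nu(\mathcal F)$ the \emph{covolume} of $\nu$ under $A$.

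\begin{definition}
Let $A\leq\Aut(\Gamma)$ contain the inner automorphisms. An \emph{$A$-coupling} is a measure on $\cK\times\cK$ that is invariant under the diagonal action of $A$, and whose two marginals are $\sigma$-finite and have finite covolume under $A$.
\end{definition}

\begin{theo}[Rigidity of couplings]\label{rigid}
If $\Gamma$ is one-ended, then every $A$-coupling is concentrated on the diagonal of $\cK\times\cK$.
\end{theo}

We first prove three lemmas that involve no randomness. Let $V$ be the separable Banach space of $L^1$ vector fields on $X$, on which $G$ acts isometrically.

\begin{lem}\label{quasi}
There is a continuous, $G$-equivariant map $q:X\times X\to V$ such that for all $x,y,z\in X$,
\begin{enumerate}
\item $\|q(y,z)\|\geq d(y,z)-C$,
\item $\|q(x,y)+q(y,z)-q(x,z)\|\leq C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e_y(p)$ be the unit vector at $p$ that points to $y$, with $e_y(y)=0$. Fix a Lipschitz function $\chi:[0,2]\to[0,1]$ that vanishes on $[0,\frac12]$ and equals $1$ on $[1,2]$. For a constant $\kappa$, set
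$$q(y,z)=\kappa\,\chi(|e_z-e_y|)\,(e_z-e_y).$$
If $p$ is at distance $r$ from the segment $[y,z]$, then this segment lies in a half-space at distance $r$ from $p$, so
\begin{equation}\label{visual}
|e_z(p)-e_y(p)|\leq 2/\cosh r.
\end{equation}
Thus $q(y,z)$ is a bounded vector field supported in the $3$-neighborhood of $[y,z]$, and $q$ is continuous by dominated convergence. There is $\epsilon>0$ such that $|e_z-e_y|\geq1$ at all points that are within $\epsilon$ of $[y,z]$ and at distance at least $1$ from $y$ and $z$. This gives (1), if $\kappa$ is large enough.

The vector field in (2) is supported in the $3$-neighborhood $N$ of the sides of the triangle $xyz$. Since $v\mapsto\chi(|v|)v$ is odd and Lipschitz, its length at any point is at most $C$ times the smallest of $|e_x-e_y|$, $|e_y-e_z|$ and $|e_x-e_z|$. The triangle lies within Hausdorff distance $C$ of a tripod. If $c$ is the center of this tripod, then each $p\in N$ is at distance at least $d(p,c)-C$ from one of the three sides. By \eqref{visual}, the length at $p$ is at most $Ce^{-d(p,c)}$. The part of $N$ where $t\leq d(\cdot,c)\leq t+1$ has volume at most $C$, and (2) follows.
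\end{proof}

In the next lemma, forms may take values in a fixed Euclidean space. The hypothesis $n\geq3$ is essential.

\begin{lem}\label{poincare}
There are linear operators $P_y$, depending $G$-equivariantly on $y\in X$, that take each smooth, closed, integrable $2$-form $\eta$ on $X$ to a $1$-form with
$$\|P_y\eta\|_{L^1}\leq\|\eta\|_{L^1}\quad\text{and}\quad dP_y\eta=\eta\ \text{ as distributions.}$$
\end{lem}

\begin{proof}
For $\xi\in\partial X$, let $Z$ be the unit vector field pointing away from $\xi$, and let $\phi_t$ be its flow. This flow preserves $Z$ and stretches $Z^\perp$ by $e^t$, so its Jacobian is $e^{(n-1)t}$. Hence $\|\phi_t^*\iota_Z\eta\|_{L^1}\leq e^{(2-n)t}\|\eta\|_{L^1}$, and
$$P_\xi\eta=-\int_0^\infty\phi_t^*\iota_Z\eta\,dt$$
has $L^1$ norm at most $\|\eta\|_{L^1}$. By Cartan's formula, the exterior derivative of $\int_0^T\phi_t^*\iota_Z\eta\,dt$ is $\phi_T^*\eta-\eta$. If $K\subset X$ is compact, then $\phi_T(K)$ leaves every compact set as $T\to\infty$, and so
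$$\int_K|\phi_T^*\eta|\leq e^{(3-n)T}\int_{\phi_T(K)}|\eta|\longrightarrow0.$$
Therefore $dP_\xi\eta=\eta$. Let $P_y$ be the average of the $P_\xi$ for the visual measure at $y$.
\end{proof}

\begin{lem}\label{h1}
Suppose that $\Gamma$ is one-ended and acts on $V$ through a marking. Then for every cocycle $b:\Gamma\to V$ there is a unique $v\in V$ with $b(\gamma)=\gamma v-v$ for all $\gamma$.
\end{lem}

\begin{proof}
Uniqueness holds because $\Gamma$ is infinite and acts properly on $X$, so that $V$ has no nonzero invariant vector.

Consider first a function $h:\Gamma\to\R$ for which the sum $|\nabla h|$ of the differences $|h(s\gamma)-h(\gamma)|$ over all edges of the Cayley graph is finite. We have $|\nabla h|=\int_\R|\partial\{h>t\}|\,dt$, where $\partial$ is the edge boundary. As $\Gamma$ is one-ended, for almost every $t$ the set $\{h>t\}$ is either finite or cofinite. Both cases occur for sets of $t$ of positive measure, since otherwise the integrand would be at least $1$ on a half-line. Let $c$ be the threshold between them. The group $\Gamma$ is nonamenable, so there is $L$ with $|F|\leq L|\partial F|$ for all finite $F\subset\Gamma$. Then
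$$\sum_{\gamma}|h(\gamma)-c|=\int_c^\infty|\{h>t\}|\,dt+\int_{-\infty}^c|\{h\leq t\}|\,dt\leq L\,|\nabla h|.$$

Now let $D\subset X$ be a Borel fundamental domain for the free action of $\Gamma$. Define a measurable vector field $h$ by $h=-b(\gamma)$ on $\gamma D$. The cocycle identity gives $\gamma h-h=b(\gamma)$ for all $\gamma$. Write $h$ in a measurable $\Gamma$-invariant orthonormal frame, and apply the previous paragraph to its coordinates along each orbit $\Gamma p$, $p\in D$. The constants $c$ define a $\Gamma$-invariant vector field $h_0$. Integrating over $D$, we get $\|h-h_0\|\leq nL\sum_{s\in S}\|b(s)\|$. Take $v=h-h_0$.
\end{proof}

We now fix an $A$-coupling $\lambda$, and turn it into a measure equivalence. Give $\cH\times\cH$ the measure $\mathrm{Haar}\times\mathrm{Haar}\times\lambda$, and consider the quotients
$$\Omega=(\cH\times\cH)/A,\qquad Y_1=(\cH\times\cK)/A,\qquad Y_2=(\cK\times\cH)/A,$$
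with the measures obtained by restricting to fundamental domains. The group $G\times G$ acts on $\Omega$ preserving the measure. As a space with an action of the second factor, $\Omega\cong\mathcal F\times\cH\cong G\times Y_1$. The first factor acts on $Y_1$ preserving the measure, and the total mass of $Y_1$ is the covolume of the first marginal of $\lambda$, which is finite. The same holds with the factors exchanged. These properties say that $\Omega$ is a \emph{$(G,G)$-coupling} in the sense of \cite{BFS}.

An isomorphism $\Omega\cong G\times Y_1$ as above is determined by a map $\sigma:\Omega\to G$ that is equivariant for the second factor. One says that $\Omega$ is \emph{integrable} if $\sigma$ can be chosen so that
\begin{equation}\label{integrable}
\int_{Y_1}d\big(\sigma((g,1)\omega)o,\ \sigma(\omega)o\big)<\infty\quad\text{for all }g\in G,
\end{equation}
and likewise with the factors exchanged.

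\begin{theo}[Bader--Furman--Sauer {\cite[\S1.3]{BFS}}]\label{bfs}
Let $G=\Isom(\HH^n)$, $n\geq3$, and let $\Omega$ be an integrable $(G,G)$-coupling. There is a measurable map $\Phi:\Omega\to G$ such that $\Phi((g,g')\omega)=g\,\Phi(\omega)\,g'^{-1}$ for almost every $\omega$ and all $g,g'\in G$.
\end{theo}

For a pair of markings $(\rho,\rho')$, we write $X$ for the copy of $\HH^n$ on which $\rho$ acts and $X'$ for the copy on which $\rho'$ acts. An object on $X$ and $X'$ is \emph{natural} if it depends in a Borel way on $(\rho,\rho')$, is unchanged when both markings are precomposed by the same element of $A$, and is transported by $(g,g')$ when they are conjugated by $g$ and $g'$. Since $A$ contains the inner automorphisms, natural objects are invariant under the simultaneous action of $\Gamma$ on $X$ and $X'$.

If $h:X\times X'\to[0,\infty]$ is natural, then computing $\int_\Omega h(o,o)$ in two ways gives a version of the MTP:
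\begin{equation}\label{mtp}
\int_{Y_1}\int_{X'}h(o,p)\,dp=\int_{Y_2}\int_Xh(x,o)\,dx.
\end{equation}
Note also that for a natural function $\psi:X\to[0,\infty]$, the integral $\int_{Y_1}\psi(x)$ does not depend on $x$, because the measure on $Y_1$ is $G$-invariant.

\begin{prop}\label{finitemean}
If $\Gamma$ is one-ended, there is a natural map $F:X\to X'$, defined for almost every $(\rho,\rho')$, such that $\int_{Y_1}d(F(x),F(x'))<\infty$ for all $x,x'\in X$.
\end{prop}

\begin{proof}
We begin with a natural map about which we have no estimates. For $x\in X$, let $\Sigma_x=\{\gamma: d(x,\rho(\gamma)x)\leq r\}$, where $r$ is the least number for which this set generates $\Gamma$. Put $f(x)=c_{\rho'}(\Sigma_x)$. Then $f:X\to X'$ is natural, and takes finitely many values on each bounded set. Exchanging the two markings gives a natural map $f':X'\to X$.

Take $V$ and $q$ on $X'$. Let $k\geq0$ be a smooth $G$-invariant function on $X\times X$, supported where $d\leq1$, with $\int k(x,y)\,dy=1$. Define a $V$-valued function $Q_z$ on $X$ for each $z\in X'$, and a $V$-valued $1$-form $\alpha$ on $X$, by
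$$Q_z(x)=\int k(x,y)\,q(fy,z)\,dy,\qquad \alpha(x)=\iint k(x,v)\,d_xk(x,y)\,q(fv,fy)\,dv\,dy.$$
These are smooth. Since $\int d_xk(x,y)\,dy=0$, if we abbreviate $\delta(v,y)=q(fv,fy)+q(fy,z)-q(fv,z)$ then
$$\alpha+dQ_z=\iint k(x,v)\,d_xk(x,y)\,\delta(v,y),\qquad d\alpha=\iint d_xk(x,v)\wedge d_xk(x,y)\,\delta(v,y).$$
So by Lemma \ref{quasi}, at every point of $X$ and for every $z\in X'$,
\begin{equation}\label{bounds}
\|\alpha+dQ_z\|\leq C,\qquad\|d\alpha\|\leq C.
\end{equation}
Here, for a $V$-valued form $\eta$ and $p\in X'$, we write $\eta_p$ for the $T_pX'$-valued form on $X$ obtained by evaluating at $p$, and we use the norm $\|\eta(x)\|=\int_{X'}|\eta_p(x)|\,dp$.

The form $\alpha$ records the derivative of $f$, and its norm need not be integrable on $Y_1$. We will show that it differs from an integrable form by the derivative of a natural function.

\begin{claim}\label{fill}
There is a natural $V$-valued $1$-form $\beta$ on $X$ such that $\int_{Y_1}\|\beta(o)\|<\infty$ and such that, almost surely, $\beta$ is locally integrable and $d\beta=d\alpha$ as distributions.
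\end{claim}

\begin{proof}
By \eqref{mtp} and \eqref{bounds},
$$\int_{Y_2}\|d\alpha_o\|_{L^1(X)}=\int_{Y_1}\|d\alpha(o)\|<\infty.$$
Hence for almost every pair of markings and almost every $p\in X'$, the closed form $d\alpha_p$ is integrable on $X$. Set $\beta_p=P_{f'(p)}\,d\alpha_p$, and set $\beta_p=0$ if $d\alpha_p$ is not integrable. This is natural. By \eqref{mtp} and Lemma \ref{poincare},
$$\int_{Y_1}\|\beta(o)\|=\int_{Y_2}\|\beta_o\|_{L^1(X)}\leq\int_{Y_2}\|d\alpha_o\|_{L^1(X)}<\infty.$$
The left side is unchanged if $o$ is replaced by any $x\in X$, so almost surely $\beta$ is a locally integrable $V$-valued form. Finally, $d\beta_p=d\alpha_p$ for almost every $p$, so $d\beta=d\alpha$ by Fubini's theorem.
\end{proof}

\begin{claim}\label{primitive}
Almost surely, there is a natural locally integrable $u:X\to V$ with $du=\alpha-\beta$.
\end{claim}

\begin{proof}
The form $\alpha-\beta$ is closed and locally integrable, and $X$ is diffeomorphic to $\R^n$. So it has a locally integrable primitive $u_0$, unique up to adding a constant in $V$. (As for scalar forms, mollify and use the Poincar\'e inequality.) Let $\Gamma$ act on functions $X\to V$ through both markings. Since $\alpha-\beta$ is $\Gamma$-invariant, $b(\gamma)=\gamma u_0-u_0$ is constant on $X$, and $b:\Gamma\to V$ is a cocycle. By Lemma \ref{h1}, exactly one primitive $u=u_0-v$ is $\Gamma$-invariant.

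If $u_0$ is normalized to have mean zero on $B(o,1)$, then it is a Borel function of $(\rho,\rho')$. So is $v$, since its graph is Borel. The rest of naturality follows from the uniqueness of $u$.
\end{proof}

It remains to read off a point of $X'$ from $u$. For $z\in X'$, let
$$W_z(x)=\int k(x,y)\,\big(Q_z(y)+u(y)\big)\,dy\ \in V.$$
By \eqref{bounds}, $d(Q_z+u)=(dQ_z+\alpha)-\beta$ has norm at most $C+\|\beta\|$. As $\int d_xk(x,y)\,dy=0$, the Poincar\'e inequality gives
\begin{equation}\label{uniform}
\|dW_z(x)\|\leq\psi(x):=C+C\int_{B(x,1)}\|\beta\|\qquad\text{for all }z\in X'.
\end{equation}
The function $\psi$ is natural, and $\int_{Y_1}\psi(o)<\infty$ by Claim \ref{fill}. For $x\in X$, define $\varphi_x:X'\to\R$ by
$$\varphi_x(y)=\sup_{z\in X'}\big(d(y,z)-\|W_z(x)\|\big).$$
For fixed $x$, Lemma \ref{quasi} (2) shows that $W_z(x)-q(fx,z)$ is bounded independently of $z$. By Lemma \ref{quasi} (1), the supremum is therefore finite. So $\varphi_x$ is $1$-Lipschitz, and it tends to $+\infty$ at infinity.

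If $m$ is the midpoint of $y,y'\in X'$ and $D=d(y,y')$, then
$$\cosh d(m,z)=\frac{\cosh d(y,z)+\cosh d(y',z)}{2\cosh(D/2)}$$
for all $z$. As $\log\cosh$ is increasing and $1$-Lipschitz on $[0,\infty)$, it follows that
\begin{equation}\label{midpoint}
\varphi_x(m)\leq\max\{\varphi_x(y),\varphi_x(y')\}-\log\cosh(D/2).
\end{equation}
In particular, $\varphi_x$ attains its minimum at a unique point $F(x)$, and $F$ is natural.

Given $x,x'\in X$, let $I$ be the integral of $\psi$ along $[x,x']$. By \eqref{uniform}, $|\varphi_x-\varphi_{x'}|\leq I$ everywhere, so $\varphi_x(F(x'))\leq\min\varphi_x+2I$. Applying \eqref{midpoint} to $F(x)$ and $F(x')$, we get
$$d(F(x),F(x'))\leq4I+2\log2.$$
Since $\int_{Y_1}I=d(x,x')\int_{Y_1}\psi(o)$ is finite, Proposition \ref{finitemean} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Write $F_\omega$ for the map of Proposition \ref{finitemean}, where $\omega\in\Omega$. The map $\omega\mapsto F_\omega(o)$ is equivariant for the second factor of $G\times G$. So after multiplying $\sigma$ on the right by a Borel function $Y_1\to G$, we may assume that $\sigma(\omega)o=F_\omega(o)$. Then $\sigma((g,1)\omega)o=F_\omega(g^{-1}o)$, and \eqref{integrable} holds. The same argument applies with the factors exchanged, so $\Omega$ is integrable.

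Let $\Phi$ be given by Theorem \ref{bfs}. As $A$ contains the inner automorphisms, the class $\omega\in\Omega$ of $(\rho,\rho')$ is fixed by $(\rho(\gamma),\rho'(\gamma))$ for every $\gamma\in\Gamma$. Thus, almost everywhere, $\Phi(\omega)=\rho(\gamma)\Phi(\omega)\rho'(\gamma)^{-1}$ for all $\gamma$. This says that $\rho$ and $\rho'$ are conjugate.
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{irs}}\label{proofs}

We will use that almost every infinite subgroup in a discrete IRS of $G$ has limit set $\partial X$. This is \cite[Proposition 11.3]{7s}, applied to the intersection with the identity component of $G$.

Let $\mu$ be as in Theorem \ref{irs}. A finitely generated subgroup of $G\subset\mathrm{GL}_{n+1}(\R)$ has its entries in a finitely generated field, so there are only countably many such groups up to isomorphism. By ergodicity, $\mu$-almost every subgroup is isomorphic to one fixed group $\Lambda_0<G$.

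By \cite[Theorem 6.11]{Rag}, $\Lambda_0$ has a \emph{neat} subgroup of finite index, i.e.\ one in which the eigenvalues of each element generate a torsion free group. As $\Lambda_0$ is finitely generated, we can choose such a subgroup $\Gamma$ that is characteristic. It is torsion free, one-ended and not a surface group. Every subgroup of $\Gamma$ has connected Zariski closure, so its virtually abelian subgroups are abelian. Elementary discrete subgroups of $G$ are finitely generated and virtually abelian, and the others contain nonabelian free groups. We deduce:
\begin{itemize}
\item a subgroup of $\Gamma$ that is \emph{small}, i.e.\ contains no nonabelian free group, is finitely generated abelian,
\item $\Gamma$ is \emph{CSA}, i.e.\ its maximal abelian subgroups are malnormal, because they are the stabilizers of the fixed sets in $\partial X$ of nontrivial elements.
\end{itemize}

Passing from each subgroup to its characteristic copy of $\Gamma$ turns $\mu$ into an ergodic IRS $\mu_\Gamma$, concentrated on images of markings of $\Gamma$. Integrating the counting measures on the fibers of $\rho\mapsto\rho(\Gamma)$ against $\mu_\Gamma$, we get a $\sigma$-finite measure on $\cH$ that is invariant under $G\times\Aut(\Gamma)$. It equals $\tilde\nu$ for a measure $\nu$ on $\cK$ that is $\Aut(\Gamma)$-invariant, with covolume $1$.

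We will show in turn that $\Gamma$ does not split over an abelian subgroup, that $\nu$ is finite, and that $\nu$ is a point mass. The first step uses the following consequence of \cite[Theorem 9.5]{GL}, where $T$ is the collapsed tree of cylinders of an abelian JSJ tree.

\begin{theo}[Guirardel--Levitt]\label{jsj}
Let $\Gamma$ be a finitely generated, torsion free, one-ended, nonabelian CSA group. Then $\Gamma$ acts minimally and without inversions on a tree $T$, with abelian edge stabilizers, and the action extends to $\Aut(\Gamma)$. If $T$ is a point, then $\Gamma$ either is a closed surface group or does not split over an abelian subgroup.
\end{theo}

\begin{lem}\label{nosplit}
The group $\Gamma$ does not split over an abelian subgroup.
\end{lem}

\begin{proof}
Otherwise, the tree $T$ of Theorem \ref{jsj} has an oriented edge $e$. Its stabilizer $\Gamma_e$ is nontrivial, since $\Gamma$ is one-ended. Fix $1\neq c\in\Gamma_e$.

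\begin{claim}\label{nonabelian}
There is a finite index normal subgroup $\Gamma'\lhd\Gamma$ containing $\Gamma_e$, such that the splitting of $\Gamma'$ obtained by collapsing all edges outside $\Gamma'e$ has nonabelian vertex groups.
\end{claim}

\begin{proof}
Try $\Gamma'=\Gamma$ first. If the splitting is an HNN extension with abelian vertex group, or an amalgam of two abelian groups, then the CSA property makes $\Gamma$ abelian. So we are done unless $\Gamma=P*_{\Gamma_e}P'$ with $P$ abelian and $P'$ nonabelian. In that case $P/\Gamma_e$ is a nontrivial finitely generated abelian group, so it maps onto $\Z/p$ for some prime $p$. Extend this to a map $\Gamma\to\Z/p$ that kills $P'$, and let $\Gamma'$ be the kernel. The quotient by $\Gamma'$ of the Bass--Serre tree of the amalgam is a star with $p$ leaves, each of which carries a conjugate of $P'$. After collapsing all its edges but one, both vertex groups contain such a conjugate.
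\end{proof}

Let $\tau\in\Aut(\Gamma')$ be the Dehn twist by $c$ in this splitting. That is, $\tau$ is the identity on the stabilizer $P_1$ of the origin $v$ of $e$. For an amalgam, $\tau$ is conjugation by $c$ on the stabilizer of the other endpoint. For an HNN extension, $\tau(t)=ct$, where the other endpoint is $tv$. By Claim \ref{nonabelian} and the CSA property, $\tau$ has infinite order.

Let $A_0\leq\Aut(\Gamma)$ be the stabilizer of the triple $(\Gamma',e,c)$. Its action on $\Gamma'$ commutes with $\tau$, as one sees from the formulas above. Let $A=\Gamma'A_0$, where $\Gamma'$ acts by inner automorphisms.

\begin{claim}\label{covolume}
There is an $A$-invariant Borel set $\cK_0\subset\cK$ such that the restriction of $\nu$ to $\cK_0$ has finite, positive covolume under $A$.
\end{claim}

\begin{proof}
We view $\Theta=\Aut(\Gamma)/A$ as the set of translates $(\Gamma'',e'',c'')$ of our triple, each taken modulo the action of its own $\Gamma''$. Call the pair $(\Gamma'',\Gamma''e'')$ the \emph{type} of the translate. There are finitely many types, since $\Gamma$ has finitely many subgroups of a given index and $\Gamma\backslash T$ is finite. The translates of a given type are parametrized by a set of elements $c''$ of the abelian group $\Gamma_{e''}$.

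For a marking $\rho$, the group $\rho(\Gamma_{e''})$ either is generated by a loxodromic element or is parabolic. Measure its elements by their translation length in $X$ in the first case, and by their Euclidean translation length on an invariant horosphere in the second. Only finitely many elements have length below a given bound. In the parabolic case this is Bieberbach's theorem, which gives an invariant affine subspace with cocompact action. Changing the horosphere only rescales the lengths.

Let $\Theta(\rho)\subset\Theta$ consist of the translates for which $c''$ is shortest within its type. This is a finite nonempty set. It depends only on the conjugacy class of $\rho$, and $\Theta(\rho\circ a)=a^{-1}\Theta(\rho)$. By ergodicity of $\mu_\Gamma$, its cardinality is almost surely a constant $N$. Let $\cK_0$ be the set of classes for which $\Theta(\rho)$ contains the original triple. The $A$-orbits of markings that lie over $\cK_0$ and have the same image as $\rho$ are in bijection with $\Theta(\rho)$, so the covolume is $N$.
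\end{proof}

Markings have trivial centralizers and $\Gamma'$ is normal. So restriction to $\Gamma'$ embeds $\cH(\Gamma)$ in $\cH(\Gamma')$, and embeds $A$ in $\Aut(\Gamma')$ as a subgroup containing the inner automorphisms. The restriction of $\nu$ to $\cK_0$ becomes a nonzero $A$-invariant measure $\nu_0$ on $\cK(\Gamma')$ of finite covolume. Push it forward under
$$[\rho]\longmapsto([\rho],[\rho\circ\tau]).$$
The result is $A$-invariant, since $\tau$ commutes with $A$ up to inner automorphisms. For the same reason $\tau$ normalizes $A$, so the second marginal has the same covolume as $\nu_0$. We have built an $A$-coupling for the one-ended group $\Gamma'$.

By Theorem \ref{rigid}, there are a marking $\rho$ of $\Gamma'$ and $g\in G$ with $\rho\circ\tau=g\rho g^{-1}$. Then $g$ commutes with $\rho(P_1)$, which is not elementary as $P_1$ is not abelian. So $g$ fixes at least three points of $\partial X$, and is elliptic. It also lies in the discrete normalizer of $\rho(\Gamma')$, so it has finite order. Then $\tau$ has finite order, a contradiction.
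\end{proof}

\begin{lem}\label{finite}
The measure $\nu$ is finite.
\end{lem}

\begin{proof}
Write $\ell(\rho)=\max_{s\in S}d(o,\rho(s)o)$. We first show that there is $R$ such that every marking has a conjugate with $\ell\leq R$. If not, there is a sequence of discrete, faithful representations of $\Gamma$ that diverges modulo conjugation. By \cite{Mor,Bes,Pau}, $\Gamma$ then acts on an $\R$-tree with no global fixed point and with small arc stabilizers. Guirardel \cite[\S5]{Gui} proved that a finitely generated group with such an action splits over a small subgroup, provided that all its small subgroups are finitely generated. This contradicts Lemma \ref{nosplit}.

Next, we bound the number of markings with $\ell\leq R+2$ and with a given image. Let $U$ be a Zassenhaus neighborhood of the identity in $G$, so that a discrete group generated by elements of $U$ is nilpotent. Choose an identity neighborhood $U'\subset U$ with $gU'g^{-1}\subset U$ whenever $d(o,go)\leq R+2$. Suppose that $\ell(\rho)\leq R+2$ and $1\neq h\in\rho(\Gamma)\cap U'$. For each $s\in S$, the elements $h$ and $\rho(s)h\rho(s)^{-1}$ generate a torsion free elementary group, so they have the same fixed points in $\partial X$. Then $\rho(\Gamma)$ preserves a set of one or two points of $\partial X$, which is impossible.

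Thus $\rho(\Gamma)\cap U'$ is trivial, and the number of elements of $\rho(\Gamma)$ that move $o$ by at most $R+2$ is bounded independently of $\rho$. So is the number of markings with $\ell\leq R+2$ and image $\rho(\Gamma)$. It follows that $\tilde\nu\{\ell\leq R+2\}<\infty$. On the other hand, if $\ell(\rho)\leq R$ then $\ell(g\rho g^{-1})\leq R+2$ whenever $d(o,go)\leq1$. Hence
$$\vol\,B(o,1)\cdot\nu(\cK)\leq\tilde\nu\{\ell\leq R+2\}<\infty.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{irs}]
By Lemma \ref{finite}, both marginals of $\nu\times\nu$ are finite multiples of $\nu$, so $\nu\times\nu$ is an $\Aut(\Gamma)$-coupling. By Theorem \ref{rigid} it lives on the diagonal. Therefore $\nu$ is concentrated at a single point $[\rho]$.

So $\mu$-almost every subgroup is conjugate to a finitely generated subgroup of the normalizer of $\rho(\Gamma)$. This normalizer is countable, so only countably many conjugacy classes arise. By ergodicity, $\mu$ is concentrated on one of them, say that of $\Lambda$. Then $\mu$ is a $G$-invariant probability measure on $G/N_G(\Lambda)$. As $N_G(\Lambda)$ is discrete, it is a lattice.

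Now let $j:\Lambda\to\Lambda'$ be an isomorphism as in the statement. Use $j$ to choose the same group $\Gamma$ for $\mu'$, and let $\nu'$ be the resulting point mass. Then $\nu\times\nu'$ is a coupling, so $\nu'$ is also concentrated at $[\rho]$. Every marking onto the characteristic copy of $\Gamma$ in $\Lambda$ or in $\Lambda'$ thus lies in $[\rho]$, so on the first of these copies $j$ is conjugation by some $g\in G$. For $h\in\Lambda$, the isometries $j(h)$ and $ghg^{-1}$ induce the same automorphism of the second copy, whose centralizer is trivial. Hence they are equal. Countability follows, since there are only countably many isomorphism types.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $M=\Lambda\backslash X$, where the law of $\Lambda$ is a discrete, torsion free IRS of $G$. By the ergodic decomposition, we may assume that this IRS is ergodic and that $\Lambda$ is almost surely finitely generated, of a fixed isomorphism type.

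If $\Lambda$ is trivial, then $M=\HH^n$ satisfies (1). Otherwise $\Lambda$ has full limit set, so it has one end or infinitely many. In the second case it is a nontrivial free product, by Stallings' theorem. If $\Lambda$ is virtually a closed surface group, then being torsion free it is a Poincar\'e duality group of dimension two, and hence a closed surface group \cite{Eck}. In the remaining case, Theorem \ref{irs} shows that $N_G(\Lambda)$ is a lattice, and $M$ is a regular cover of $N_G(\Lambda)\backslash X$.
\end{proof}

\end{document}
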